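\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\WD}{WD}
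\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Non-self-dual cuspidal cohomology]{Non-self-dual classes in the cuspidal cohomology of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lefschetz number of an outer automorphism of $\SL_n$ detects only cusp forms which are self-dual up to twist. We construct cohomology classes at the opposite extreme, whose Galois representations have Zariski dense image in $\GL_n$. We prove that the congruence subgroups of $\SL_3(\Z)$ carry infinitely many such eigenclasses up to twist, and that for every $n\ge 3$ such classes exist over some totally real field. The classes come from hypergeometric local systems which descend to a non-split torus over $\Q$. The construction also gives, for every $n\geq 3$, compatible systems over $\Q$ with Hodge--Tate weights $0,1,\dots,n-1$ and monodromy group $\GL_n$.
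\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field and let $\Gamma\subset \SL_n(F)$ be a congruence subgroup, where $n\ge 3$. The Euler characteristic of $\Gamma$ is zero, so it gives no reason for $\Gamma$ to have cuspidal cohomology. One way to produce classes, due to Harder and Rohlfs (see \cite{Rohlfs}), is to compute the Lefschetz number of an outer automorphism. Borel, Labesse and Schwermer \cite{BLS} proved in this way that cuspidal cohomology exists. Kionke \cite{Kionke} obtained a closed formula for symplectic involutions of inner forms, and from it a polynomial lower bound for the total Betti number. However, an outer automorphism carries the classes belonging to an automorphic representation $\pi$ to those belonging to $\pi^\vee$. Its trace therefore sees $\pi$ only if $\pi^\vee$ is a twist of $\pi$. Classes can also be obtained by functorial lifting, for instance by automorphic induction \cite{Clozel87,RW}. In either case they originate on a smaller group. This article is about the classes which do not.

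A regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ of weight zero contributes to $H^\bullet_{\mathrm{cusp}}(\Gamma,\C)$ for some $\Gamma$. For every prime $\ell$ and every isomorphism $\iota\colon\overline{\Q}_\ell\to\C$ it has a Galois representation $r_\iota(\pi)$ \cite{HLTT,Scholze}. We say that $\pi$ has \emph{full monodromy} if every $r_\iota(\pi)$ has Zariski dense image in $\GL_n$. Such a $\pi$ is not essentially self-dual, is not induced, and is not a tensor product or a symmetric power of representations of smaller rank.

Very little is known about the existence of these representations. For $n=3$ and $F=\Q$, non-self-dual classes were found by computer by Ash, Grayson and Green \cite{AGG}, and the list has since been extended, recently by Porat \cite{Porat}. Such classes appear to be sporadic and $p$-adically rigid \cite{APS}. Van Geemen and Top \cite{vGT} constructed a family of non-self-dual motives of rank three over $\Q$. Ito, Koshikawa and Mieda \cite{IKM} proved that one member matches a computed class, and Miagkov \cite{Miagkov} proved potential automorphy for the family. For $n=4$ the computations in \cite{AGM} found no class of this kind. Over imaginary CM fields containing suitable roots of unity there are non-self-dual examples in all ranks \cite{Qian,ACampo}, but those constructions need the roots of unity. To our knowledge, only finitely many twist classes with full monodromy were known for $\GL_3$ over $\Q$, and none was known for $n\ge4$ over any totally real field.

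\subsection{The main result}

\begin{maintheorem}\leavevmode
\begin{enumerate}
\item[(a)] There are infinitely many regular algebraic cuspidal automorphic representations of $\GL_3(\A_\Q)$ of weight zero with full monodromy, no two of which are twists of each other. They can be chosen to have Hecke eigenvalues in $\Q(\sqrt{-7})$, and to be supercuspidal at each prime of a given finite set of odd primes $q\equiv 2,4 \pmod 7$.
\item[(b)] Let $n\ge3$. There are infinitely many compatible systems $(\rho_\lambda)$ of $n$-dimensional representations of $\Gal(\overline\Q/\Q)$ with coefficients in $\Q(\sqrt{-3})$, no two of which are twists of each other, with the following properties. Every $\rho_\lambda$ occurs in the cohomology of a variety over $\Q$, has Hodge--Tate weights $0,1,\dots,n-1$, and has Zariski dense image in $\GL_n$. Each system becomes automorphic over some totally real field $F$.

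In particular, for every $n\ge3$ there are a totally real field $F$ and a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$ of weight zero with full monodromy.
\end{enumerate}
\end{maintheorem}

The field $F$ in (b) depends on the system. One expects that $F=\Q$ will do, but we do not prove this.

\subsection{Applications}

\subsubsection{The number of non-self-dual cusp forms}
The representations in (a) are indexed by a set of integers of positive density. This gives a polynomial lower bound, which we prove in Section~\ref{sec:count}.

\begin{corollary}\label{cor:count}
There is a constant $\kappa>0$ such that, for all large $Y$, the weight zero cuspidal representations of $\GL_3(\A_\Q)$ with full monodromy and conductor at most $Y$ fall into at least $\kappa Y^{1/6}$ twist classes.
\end{corollary}

\subsubsection{Cocompact lattices}
Let $D$ be a central division algebra of degree three over $\Q$. As $D$ is not isomorphic to its opposite, the group $\SL_1(D)$ has no outer automorphism over $\Q$ at all.

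\begin{corollary}
Suppose that $D$ ramifies only at odd primes $q\equiv2,4\pmod 7$. Then the complex cohomology of the congruence subgroups of $\SL_1(D)$ contains infinitely many twist classes of Hecke eigensystems with full monodromy.
\end{corollary}
\begin{proof}
Choose the representations in (a) to be supercuspidal where $D$ ramifies. They transfer to $D^\times$ by the Jacquet--Langlands correspondence \cite{Badulescu}. The algebra $D$ splits at infinity, so the transfers are cohomological with trivial coefficients. Now apply Matsushima's formula.
\end{proof}

\subsubsection{Galois representations with open image}
Katz \cite{KatzBig} used curves to construct motivic representations of $\Gal(\overline\Q/\Q)$ with open image in $\GL_n(\Q_\ell)$ for even $n\ge6$. These have only two Hodge--Tate weights.

\begin{corollary}
For every $n\ge3$ and every prime $\ell\equiv1\pmod 3$ there is a representation $\Gal(\overline\Q/\Q)\to\GL_n(\Q_\ell)$ of geometric origin with open image and distinct Hodge--Tate weights.
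\end{corollary}
\begin{proof}
Take $\rho_\lambda$ as in (b) with $\lambda\mid\ell$. By density, the Lie algebra of its image is a non-central ideal of $\mathfrak{gl}_n(\Q_\ell)$. It is larger than $\mathfrak{sl}_n$ because $\det\rho_\lambda$ has infinite order.
\end{proof}

\subsection{The idea of the construction}
Consider a hypergeometric local system on $\Gm\smallsetminus\{1\}$ with exponents $\alpha_i$ at $0$ and $\beta_i$ at $\infty$. If it descends to the split torus over $\Q$, then its exponents are stable under negation and it is self-dual. On the norm-one torus of an imaginary quadratic field, complex conjugation also exchanges $0$ and $\infty$. When $\beta_i=\alpha_i+\frac12$ this allows a quadratic twist of the system to descend to $\Q$ without being self-dual. If moreover the $\alpha_i$ lie in an open half circle of $\mathbb{R}/\Z$, all Hodge numbers are one. We use
\[
\alpha=(\tfrac13,0,\dots,0)\qquad\text{and}\qquad \alpha=(\tfrac17,\tfrac27,\tfrac47).
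\]
The second system is congruent modulo $\sqrt{-7}$ to a symmetric square, and this is how we prove its automorphy over $\Q$. Cyclic covers with rational deck transformations were already used to break self-duality in \cite{vGT} and \cite{KatzBig}.

\subsection{Structure of this article}
Section~\ref{sec:sheaves} constructs the local systems, and Section~\ref{sec:fibres} studies their fibres. Section~\ref{sec:lifting} states the automorphy theorems we need. One of them has a hypothesis which fails in our situation, and Proposition~\ref{prop:variant} redoes the step of its proof that uses this hypothesis. All other results are used as they are stated in the literature. The main theorem is proved in Section~\ref{sec:proof}.

\subsection*{Notation}
We write $G_F$ for the absolute Galois group of a field $F$, and $\epsilon$ for the cyclotomic character, which has Hodge--Tate weight $-1$. A bar over a representation denotes reduction. We call $\rho$ \emph{automorphic of weight zero} if $\rho\cong r_\iota(\pi)$ for a regular algebraic cuspidal $\pi$ of weight zero.

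Let $L/\Q_p$ be finite, and let $\rho_1,\rho_2\colon G_L\to\GL_n(\overline\Z_p)$ be crystalline with the same Hodge--Tate weights. We write $\rho_1\sim\rho_2$ if they have isomorphic reductions and lie on the same geometric irreducible component of the generic fibre of the crystalline lifting ring. This generic fibre is regular \cite{KisinPst}, so $\sim$ is an equivalence relation. It is preserved by restriction and by symmetric powers. One has $\rho\sim\rho\otimes\eta$ if $\eta$ is unramified with trivial reduction. See \cite[\S1.4]{BLGGT}.

\section{Hypergeometric sheaves on non-split tori}\label{sec:sheaves}

Let $N\in\{3,7\}$, and put $\zeta=e^{2\pi i/N}$, $\delta=\sqrt{-N}$, $E=\Q(\zeta)$ and $K=\Q(\delta)\subseteq E$. We treat two cases together. In each, $B$ is an \'etale $K$-algebra of degree $n$.
\begin{itemize}
\item[(I)] $N=3$, $n\ge3$, $B=K^n$ and $(e_1,\dots,e_n)=(1,0,\dots,0)$.
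\item[(II)] $N=7$, $n=3$, $B=E$ and $(e_1,e_2,e_3)=(1,2,4)$.
\end{itemize}

\subsection{Two tori and an isogeny}
Let $T$ and $S$ be the tori over $\Q$ defined by the equation $z\bar z=1$ in $K$ and in $B$ respectively. The norm $\nu=\mathrm{N}_{B/K}$ maps $S$ to $T$. We identify $T_K$ with $\Gm$, with coordinate $t$. The $K$-algebra homomorphisms $B\to E$ give coordinates $z_1,\dots,z_n$ on $S_E\cong\Gm^n$, and $\nu=z_1\cdots z_n$. In case (II) we number them so that $z_i$ sends $\zeta$ to $\zeta^{1/e_i}$, the inverse being taken modulo $7$. Put $m=\prod_i z_i^{e_i}$.

\begin{lemma}
There is an isogeny $S'\to S$ of tori over $\Q$, with kernel the constant group $\Z/N$, which over $E$ is the cover $w^N=m$.
\end{lemma}
\begin{proof}
Write the character group $X^*(S)$ additively, and let $\sigma_k\in\Gal(E/\Q)$ send $\zeta$ to $\zeta^k$. We claim that $\sigma_km\equiv km \pmod{N}$. In case (I) this holds because complex conjugation acts as $-1$. In case (II) let $\tau_j$ be the character given by the embedding $\zeta\mapsto\zeta^j$. Then $\tau_{-j}=-\tau_j$ and $\sigma_k\tau_j=\tau_{kj}$, so the claim follows from
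\[
m\equiv\sum_{j\in(\Z/7)^\times/\pm1}j^{-1}\tau_j \pmod 7 .
\]
Hence $X^*(S)+\Z\cdot m/N$ is Galois stable, and it is the character group of a torus $S'$. Its quotient by $X^*(S)$ is the Galois module $\mu_N$, whose Cartier dual is $\Z/N$.
\end{proof}

\subsection{The family}
Let $U=T\smallsetminus\{1\}$. On $\nu^{-1}(U)\subset S$ consider the function
\[
f(z)=\delta^{n+1}\,\frac{\mathrm{N}_{B/K}(1-z)}{1-\nu(z)} .
\]
Replacing $z$ by $\bar z=z^{-1}$ multiplies the numerator of the fraction by $(-1)^n\nu(z)^{-1}$ and the denominator by $-\nu(z)^{-1}$. Since $\bar\delta=-\delta$, the function $f$ is defined over $\Q$. Let $X$ be the \'etale double cover $y^2=f$ of the open subset of $S'$ on which $f$ is defined and non-zero, and let $\varphi\colon X\to U$ be the map induced by $\nu$. Over $E$ the fibre $X_t$ is given by
\begin{equation}\label{eq:fibre}
z_1\cdots z_n=t,\qquad w^N=\prod_i z_i^{e_i},\qquad (1-t)\,y^2=\delta^{n+1}\prod_i(1-z_i)\ne0 .
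\end{equation}
It is smooth and affine of dimension $n-1$. The group $\Delta=\Z/N\times\Z/2$ acts on $X$ over $U$ by automorphisms \emph{defined over $\Q$}. All of this extends to $\Z[1/2N]$.

Let $\chi\colon\Delta\to E^\times$ be the faithful character which cuts out the Kummer sheaf of $m^{1/N}f^{1/2}$. For a finite place $\lambda\mid\ell$ of $E$ we define
\[
\V_\lambda=(R^{n-1}\varphi_!E_\lambda)^\chi .
\]
Let $g_0,g_1,g_\infty$ be its monodromies around $t=0,1,\infty$, chosen so that their product is $1$.

\begin{proposition}\label{prop:sheaf}\leavevmode
\begin{enumerate}
\item One has $(R^i\varphi_!E_\lambda)^\chi=0$ for $i\ne n-1$. The sheaf $\V_\lambda$ is lisse of rank $n$ on $U_{\Z[1/2N\ell]}$, pure of weight $n-1$, and geometrically absolutely irreducible. Its Frobenius polynomials have coefficients in $E$ and do not depend on $\lambda$.
\item The element $-g_1$ is a pseudo-reflection. In a suitable basis, $g_0$ and $-g_\infty^{-1}$ are the companion matrices of $\prod_i(x-\zeta^{e_i})$ and $\prod_i(x+\zeta^{e_i})$.
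\end{enumerate}
\end{proposition}
\begin{proof}
Apart from the assertion on Frobenius polynomials, everything can be checked over $\Z[\zeta,1/2N\ell]$. By \eqref{eq:fibre}, the complex $(R\varphi_!E_\lambda)^\chi$ is there the tensor product of two factors. The first is the quadratic Kummer sheaf of $\delta^{n+1}/(1-t)$. The second is the multiplicative $!$-convolution of the $n$ Kummer sheaves of $z^{e_i/N}(1-z)^{1/2}$. This convolution is the hypergeometric complex with parameters
\[
\alpha_i=e_i/N,\qquad \beta_i=e_i/N+1/2 .
\]
As $N$ is odd, no $\alpha_i$ is congruent to a $\beta_j$ modulo $\Z$. By \cite[Thm.~8.4.2]{ESDE} and \cite[\S4]{KatzDwork}, the convolution is therefore concentrated in degree $n-1$, and away from $t=1$ it is lisse of rank $n$, pure of weight $n-1$ and geometrically irreducible. It has exponents $\alpha_i$ at $0$, exponents $-\beta_i$ at $\infty$, and a pseudo-reflection at $1$. The quadratic factor changes the signs of the monodromies at $1$ and $\infty$. The description by companion matrices is Levelt's theorem \cite[Thm.~3.5]{BH}. Finally, since only one degree occurs, the assertion on Frobenius polynomials follows from the Lefschetz trace formula.
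\end{proof}

\begin{remark}\label{rem:coefficients}
In case (II) the automorphism $\zeta\mapsto\zeta^2$ of $B$ preserves $\nu$ and $f$. It lifts to an automorphism of $X$ over $U$ which acts on $\Z/7$ with order three. Thus the Frobenius polynomials have coefficients in $K$.
\end{remark}

\subsection{The monodromy group}
Let $\Lambda=\langle g_0,g_\infty\rangle\subset\GL_n(\OO_E)$ be the geometric monodromy group.

\begin{proposition}\label{prop:monodromy}
The Zariski closure of $\Lambda$ contains $\SL_n$. In case (I), the reduction of $\Lambda$ modulo $\lambda\mid p$ contains $\SL_n(\F_p)$ for all large primes $p\equiv1\pmod3$.
\end{proposition}
\begin{proof}
Let $M$ be the identity component of the closure. It is semisimple by Deligne's theorem \cite[4.2.9]{Deligne}. It is non-trivial because the $\alpha_i$ and the $\beta_i$ do not interlace \cite[Thm.~4.8]{BH}. As $\Lambda$ is irreducible, the irreducible constituents of $M$ all have the same dimension $d\ge2$, and $d$ divides $n$. In case (II) this gives $d=n$. In case (I) the group $M$ contains $u=g_0^3$, which is unipotent with a Jordan block of size $n-1>n/2$. So again $d=n$.

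An irreducible connected semisimple group which is normalised by a pseudo-reflection is $\SL_n$, $\SO_n$ or $\Sp_n$ (see \cite[Prop.~6.4]{BH} and \cite[Ch.~1]{ESDE}). In the last two cases $g_0$ would be a similitude, so its multiset of eigenvalues would be stable under a map $x\mapsto c/x$. In case (I) the multiple eigenvalue $1$ forces $c=1$, and then $\zeta=\zeta^{-1}$, which is false. In case (II) one eigenvalue $x$ would satisfy $x^2=c$ and the other two would have product $c$. This gives $x^3=\det g_0=1$, which is also false. Hence $M=\SL_n$.

In case (I) the $\Lambda$-conjugates of $\log u$ therefore span $\mathfrak{sl}_n(E)$. Their reductions span $\mathfrak{sl}_n(\F_p)$ for almost all split $p$. The second assertion now follows from \cite[Thm.~B]{Nori}.
\end{proof}

\subsection{Duality}
The sheaf $\V_\lambda$ is not self-dual, but it has a self-dual fibre. Let $j\colon U\to U$ be the inversion $t\mapsto t^{-1}$.

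\begin{lemma}\label{lem:duality}
In case (II) there is a perfect pairing $\V_\lambda\otimes j^*\V_\lambda\to E_\lambda(-2)$ on $U_\Q$. It is symmetric on the fibre at $t=-1$.
\end{lemma}
\begin{proof}
Inversion on $S'$ lies over $j$, acts as $-1$ on $\Z/7$, and preserves $f$ because $n=3$ is odd. So $j^*\V_\lambda$ is the eigensheaf of $\bar\chi$, and its Frobenius traces are the complex conjugates of those of $\V_\lambda$. By purity they are the traces of $\V_\lambda^\vee(-2)$. Both sheaves are irreducible, so they are isomorphic by the Chebotarev theorem.

The resulting pairing is unique up to a scalar. Pulling it back by $j$ and exchanging the factors therefore multiplies it by a sign. At the fixed point $t=-1$ it is thus symmetric or alternating, and a perfect pairing in dimension three is not alternating.
\end{proof}

\section{The Galois representations of the fibres}\label{sec:fibres}

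For $t\in U(\Q)$ let $\rho_{t,\lambda}$ be the representation of $G_\Q$ on the stalk of $\V_\lambda$ at $t$, that is, on $H^{n-1}_c(X_{t,\overline\Q},E_\lambda)^\chi$. For fixed $t$ these form a compatible system.

\subsection{General properties}

\begin{proposition}\label{prop:fibre}\leavevmode
\begin{enumerate}
\item The representation $\rho_{t,\lambda}$ is de Rham at $\ell$ with Hodge--Tate weights $0,1,\dots,n-1$. Complex conjugation does not act as a scalar.
\item Let $p$ be a prime and let $\sigma$ lie in the Weil group of $\Q_p$. The trace of $\sigma$ on $\WD(\rho_{t,\lambda}|_{G_{\Q_p}})$ lies in $E$ and is the same for all $\lambda$, including those above $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The group $\Delta$ acts over $\Q$. By the comparison theorem \cite{Faltings}, the representation is therefore de Rham, and its weights are the jumps of the Hodge filtration on $H^{n-1}_c(X_t(\C),\C)^\chi$. These jumps lie in $[0,n-1]$. As $t$ varies, the spaces form a variation of mixed Hodge structure, which is pure because the local system is irreducible.

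By \cite[Thm.~1]{Fedorov} the jumps of an irreducible hypergeometric variation are, up to a common shift, the numbers
\[
\#\{i:\alpha_i<\beta_k\}-k\qquad(1\le k\le n),
\]
where the parameters are taken in $[0,1)$ in increasing order. Our quadratic twist does not affect them. In case (I) these numbers are $n-k$. In case (II) we have $14\alpha=(2,4,8)$ and $14\beta=(1,9,11)$, which gives $-1,1,0$. In both cases the jumps are distinct, so they are $0,\dots,n-1$. Complex conjugation of $X_t(\C)$ commutes with $\Delta$ and exchanges the lines of Hodge type $(n-1,0)$ and $(0,n-1)$, so it is not scalar.

(2) Let $Z$ be a smooth projective variety over $\Q_p$ with an action of $\Delta$, and let $g\in\Delta$. The alternating trace of $\sigma g$ on $\WD(H^\bullet(Z_{\overline\Q_p},\Q_\ell))$ is rational and independent of $\ell$, the case $\ell=p$ included. This extension of a theorem of Ochiai is proved in \cite[\S3.3]{IKM}. Cohomology with compact support is additive. By equivariant resolution of singularities and induction on the dimension, the same statement therefore holds for $H_c^\bullet$ of any quasi-projective $\Delta$-variety. Apply it to $X_t$, project to the $\chi$-part, and use Proposition~\ref{prop:sheaf}(1).
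\end{proof}

\begin{lemma}\label{lem:alllambda}
If $\rho_{t,\lambda}$ has Zariski dense image in $\GL_n$ for one $\lambda$, then it has for all $\lambda$.
\end{lemma}
\begin{proof}
Let $M_\lambda$ be the Zariski closure of the image of the semisimplification. Its rank is the dimension of the Zariski closure of the set of Frobenius polynomials, so it does not depend on $\lambda$. By a theorem of Serre, its group of components does not depend on $\lambda$ either (see \cite[Lem.~5.3.1]{BLGGT}). Thus every $M_\lambda$ is connected and reductive of rank $n$. Over $\overline\Q_\ell$ it is then a Levi subgroup $\prod_i\GL_{n_i}$. The determinants of the blocks are de Rham characters of $G_\Q$, hence powers of $\epsilon$ up to characters of finite order. They are multiplicatively independent, so there is only one block.
\end{proof}

\subsection{Choice of the parameter}
The map
\[
a\longmapsto t_a=\frac{a+\delta}{a-\delta}
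\]
is an isomorphism over $\Q$ from $\{a^2+N\ne0\}$ onto $U$. It sends $0$ to $-1$.

\begin{definition}
A positive integer $a$ is \emph{admissible} if $2N\mid a$ and $a^2+N$ is squarefree. It is \emph{$\lambda$-generic} if $\rho_{t_a,\lambda}(G_\Q)$ is the whole image of $\pi_1(U_\Q)$ acting on $\V_\lambda$.
\end{definition}

\begin{lemma}\label{lem:ramification}
Let $a$ be admissible, and let $q\nmid 2N\ell$ be a prime. If $q\nmid a^2+N$, then $\rho_{t_a,\lambda}$ is unramified and pure at $q$. Otherwise it is tamely ramified at $q$, and a generator of tame inertia acts by a conjugate of $g_0$. Distinct admissible integers give compatible systems which are not twists of each other.
\end{lemma}
\begin{proof}
Since $1-t_a=-2\delta/(a-\delta)$, the point $t_a$ lies in $U(\Z_q)$ if $q\nmid a^2+N$. If $q\mid a^2+N$, then $q$ splits in $K$, and $t_a$ is a uniformiser under one of the embeddings $K\to\Q_q$. By Abhyankar's lemma, the fundamental group of $\Z_q^{\mathrm{ur}}[[t]][1/t]$ is generated by a loop around $t=0$. Specialising $t$ to a uniformiser identifies this group with tame inertia. This proves the first two assertions.

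Now take $\ell=2$. The projectivisation of $\rho_{t_a,\lambda}$ ramifies at $q\nmid2N$ exactly if $q\mid a^2+N$. The number $a^2+N$ is odd, squarefree and divisible by $N$, so these primes determine it.
\end{proof}

\begin{proposition}\label{prop:parameters}
Fix $\lambda$, an integer $k\ge1$, and a finite set $\Sigma$ of odd primes which split in $K$. The admissible $\lambda$-generic integers $a$ with
\[
(2N)^k\mid a\qquad\text{and}\qquad q\mid a^2+N\quad\text{for all }q\in\Sigma
\]
contain a set of positive density. For each of them, $\rho_{t_a,\lambda'}$ has Zariski dense image in $\GL_n$ for all $\lambda'$.
\end{proposition}
\begin{proof}
Choose a residue class modulo $(2N)^k\prod_{q\in\Sigma}q^2$ on which $(2N)^k\mid a$ and each $q\in\Sigma$ divides $a^2+N$ exactly once. On this class the quadratic polynomial $a^2+N$ has no fixed square divisor, so it is squarefree with positive density \cite{Ricci}. By Hilbert irreducibility for $\ell$-adic Lie extensions, the integers which are not $\lambda$-generic lie in a thin set \cite[\S10.6]{Serre}, and a thin set has density zero.

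If $a$ is $\lambda$-generic, the image of $\rho_{t_a,\lambda}$ contains $\Lambda$. Its determinant has infinite order because the weight is positive. Apply Proposition~\ref{prop:monodromy} and Lemma~\ref{lem:alllambda}.
\end{proof}

\section{Automorphy lifting}\label{sec:lifting}

In this section $F$ is an imaginary CM field, $p>n$ is a prime, and $\rho\colon G_F\to\GL_n(\overline\Q_p)$ is continuous and unramified almost everywhere. We assume that the group $H=\rb(G_{F(\zeta_p)})$ is absolutely irreducible. We realise $\rb$ over a finite field $\F$ which contains all its eigenvalues.

\subsection{Conditions on the residual image}
The group $H$ is \emph{enormous} \cite[\S6.2]{ACC} if the following three conditions hold.
\begin{itemize}
\item[(E1)] $H$ has no quotient of order $p$.
\item[(E2)] Every simple $\F[H]$-submodule of $\ad\rb$ contains a non-zero vector fixed by some $h\in H$ with $n$ distinct eigenvalues.
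\item[(E3)] $H^1(H,\ad^0\rb)=0$.
\end{itemize}
It is \emph{adequate} \cite{Thorne,MT} if it satisfies (E1), (E3) and a weaker form of (E2). We also need the condition
\begin{itemize}
\item[(S)] $\rb(\sigma_0)$ is scalar for some $\sigma_0\in G_F\smallsetminus G_{F(\zeta_p)}$.
\end{itemize}
Finally, $\rb$ is \emph{decomposed generic} \cite[Def.~4.3.1]{ACC} if there is a prime $q\ne p$, completely split in $F$, such that at every $v\mid q$ the representation $\rb$ is unramified and no two Frobenius eigenvalues have ratio $q$.

\begin{lemma}\label{lem:scalar}
Suppose that $F/\Q$ is Galois, that $\rb$ extends to $G_\Q$, and that the abelianisation of the projective image of $G_F$ has order less than $[F(\zeta_p):F]$. Then \textup{(S)} holds and $\rb$ is decomposed generic.
\end{lemma}
\begin{proof}
The field cut out by the projective representation does not contain $\zeta_p$, which is (S). Choose $q$ with Frobenius conjugate to $\sigma_0$ in $\Gal(F(\rb,\zeta_p)/\Q)$. Then $q$ splits completely in $F$, all ratios of eigenvalues are $1$, and $q\not\equiv1\pmod p$.
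\end{proof}

\subsection{The theorems}

\begin{theorem}[Qian {\cite[Thm.~1.4]{Qian}}]\label{thm:qian}
Suppose that $H$ is enormous, that \textup{(S)} holds, and that $\rb$ is decomposed generic. Suppose that at every $v\mid p$ the representation $\rho$ is potentially semistable and upper triangular, with diagonal characters which agree with $1,\epsilon^{-1},\dots,\epsilon^{1-n}$ on an open subgroup of inertia. Then there is a finite CM extension $F'/F$ such that $\rho|_{G_{F'}}$ is automorphic of weight zero.
\end{theorem}

The weight is recorded in \cite[Thm.~6.1.2]{ACC}, from which this theorem is deduced.

\begin{theorem}[Boxer, Calegari, Gee, Newton, Thorne {\cite[Thm.~3.2.1]{BCGNT}}]\label{thm:bcgnt}
Suppose that $H$ is adequate, that \textup{(S)} holds, and that $\rb$ is decomposed generic. Suppose that $\rho$ is crystalline with Hodge--Tate weights $0,\dots,n-1$ at every $v\mid p$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_F)$ of weight zero with $\overline{r_\iota(\pi)}\cong\rb$. Suppose that for every $v\mid p$ the component $\pi_v$ is unramified and $r_\iota(\pi)|_{G_{F_v}}\sim\rho|_{G_{F_v}}$. Then $\rho$ is automorphic of weight zero.
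\end{theorem}

We shall also use soluble base change and descent \cite[Prop.~6.5.13]{ACC}. Let $F_2/F_1$ be a soluble Galois extension, where each field is totally real or CM, and let $r$ be a representation of $G_{F_1}$ which is irreducible on $G_{F_2}$. Then $r$ is automorphic of weight zero if and only if $r|_{G_{F_2}}$ is, and the two automorphic representations are related by base change at every place.

\subsection{Removing the cohomological condition}
We shall meet the group $\PSL_2(\F_7)\subset\GL_3(\F_7)$, which violates (E3). The same difficulty is familiar from $\PSL_2(\F_5)$ in dimension two, and it has the same remedy (compare \cite[\S5]{CN}).

\begin{proposition}\label{prop:variant}
Theorem~\ref{thm:bcgnt} remains true if the adequacy of $H$ is replaced by \textup{(E1)} and \textup{(E2)}.
\end{proposition}
\begin{proof}
The proof of Theorem~\ref{thm:bcgnt} first replaces $F$ by a soluble CM extension linearly disjoint from $F(\rb,\zeta_p)$. This preserves $H$ and (S). After that, adequacy serves only to construct the Taylor--Wiles data of \cite{MT}. As in \cite[Prop.~4.4]{Thorne} and \cite[\S6.2]{ACC}, the Chebotarev theorem produces these data from the following statement.

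\smallskip
\emph{Let $k\ge1$, and let $\phi$ be a cocycle with non-zero class in $H^1(G_F,\ad\rb(1))$. Then there is $\sigma\in G_{F(\zeta_{p^k})}$ such that $\rb(\sigma)$ has distinct eigenvalues and $\tr(e\,\phi(\sigma))\ne0$, where $e$ is the projector onto one of its eigenlines.}
\smallskip

We prove this without (E3). Put $F_k=F(\rb,\zeta_{p^k})$. The element $\sigma_0$ of (S) is central in $\Gal(F_k/F)\subset\GL_n(\F)\times(\Z/p^k)^\times$, and it acts on $\ad\rb(1)$ by the scalar $\bar\epsilon(\sigma_0)\ne1$. Hence
\[
H^1(\Gal(F_k/F),\ad\rb(1))=0 .
\]
The restriction of $\phi$ to $G_{F_k}$ is therefore a non-zero equivariant homomorphism, and the $\F$-span of its image contains a simple $H$-module $W$. Choose $h\in H$ and a non-zero $h$-fixed vector in $W$ as in (E2). This vector is diagonal in an eigenbasis of $h$, so $\tr(eW)\ne0$ for some eigenprojector $e$ of $h$.

By (E1) we have $\rb(G_{F(\zeta_{p^k})})=H$, so $h=\rb(\sigma_1)$ with $\sigma_1\in G_{F(\zeta_{p^k})}$. For $\tau\in G_{F_k}$ we have $\rb(\tau\sigma_1)=h$ and $\phi(\tau\sigma_1)=\phi(\tau)+\phi(\sigma_1)$. The function $\tau\mapsto\tr(e\,\phi(\tau))$ is not constant, so some $\sigma=\tau\sigma_1$ has the required property.
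\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Outline}
For part (a) we use case (II) and the prime $7$. We first show that the residual representation is a twisted symmetric square, and hence automorphic. The main point is then to verify the local condition of Theorem~\ref{thm:bcgnt}. The cover $w^7=m$ is wild at $7$, and we do not compute the reduction of $X_t$. Instead we take $t$ to be $7$-adically close to the self-dual point $-1$, where the question becomes one about two-dimensional representations. For part (b) we use case (I) and a large prime dividing $a^2+3$, at which the fibre turns out to be ordinary.

\subsection{Reduction modulo seven}
Until the end of Section~\ref{sec:proofa} we are in case (II), and $\lambda$ is the place above $7$. Let $\OO$ be the ring of integers of $E_\lambda$. Its residue field is $\F_7$. We fix a $\pi_1(U_\Q)$-stable lattice in $\V_\lambda$, write $\overline\V$ for its reduction, and write $\rho_t\colon G_\Q\to\GL_3(\OO)$ for its stalks. Let
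\[
\Omega=\Sym^2\SL_2(\F_7)\cong\PSL_2(\F_7).
\]
The normaliser of $\Omega$ in $\GL_3(\F_7)$ preserves the invariant quadratic form up to a scalar. It is therefore $\F_7^\times\times\SO_3(\F_7)=\F_7^\times\times\PGL_2(\F_7)$.

\begin{proposition}\label{prop:residual}\leavevmode
\begin{enumerate}
\item In a suitable basis, the geometric monodromy group of $\overline\V$ is $\Omega$, and the arithmetic monodromy group lies in $\F_7^\times\times\PGL_2(\F_7)$.
\item Let $\bar r\colon G_{\Q_7}\to\GL_2(\overline\F_7)$ be a representation whose symmetric square is a twist of $\rb_{-1}|_{G_{\Q_7}}$. Then $\bar r$ is irreducible.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the elliptic curve over $U_K$ given by
\[
C_t\colon\ y^2=x^3+2x^2+sx,\qquad s=\frac1{1-t}.
\]
Its discriminant is $64s^2(1-s)$, and $c_4=16(4-3s)$. Its fibres at $t=0,\infty,1$ thus have types $\mathrm{I}_1$, $\mathrm{I}_2$ and $\mathrm{III}^*$. The monodromies at $0$ and $\infty$ are unipotent and non-trivial modulo $7$, and their product has order four. So they have no common fixed line in $C[7]$, and they generate $\SL_2(\F_7)$.

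On the symmetric square of $H^1(C_t)$ the monodromies at $0$ and $\infty$ are unipotent, and the monodromy at $1$ is minus a reflection. By Levelt's theorem this local system has the description of Proposition~\ref{prop:sheaf}(2), with the polynomials $(x-1)^3$ and $(x+1)^3$. Since $\zeta\equiv1\pmod\lambda$, the Brauer--Nesbitt theorem shows that $\overline\V$ and $\Sym^2C[7]$ have the same geometric semisimplification. The latter is absolutely irreducible, so the two are geometrically isomorphic. The arithmetic monodromy group normalises the geometric one, and (1) follows.

(2) By Schur's lemma, $\rb_{-1}|_{G_K}$ is a twist of $\Sym^2C_{-1}[7]$. The curve $C_{-1}$ is defined over $\Q$ and has good reduction at $7$. Its $j$-invariant is $8000\equiv1728\pmod7$, so the reduction is supersingular. The inertia group of $\Q_7$ therefore acts on $C_{-1}[7]$ through the fundamental characters of level two, and its projective image is cyclic of order eight. Restricting to $\Q_7(\sqrt{-7})$, we see that the projective image of inertia under $\rb_{-1}$, and hence under $\bar r$, contains an element of order four.

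On the other hand, a character $G_{\Q_7}\to\overline\F_7^\times$ has order dividing six on inertia. If $\bar r$ were reducible, the order of the projective image of inertia would divide six times a power of seven.
\end{proof}

\subsection{The local representation at seven}

\begin{lemma}\label{lem:symsquare}
There are a de Rham representation $r\colon G_{\Q_7}\to\GL_2(\overline\Z_7)$ with Hodge--Tate weights $0,1$ and a potentially unramified character $\eta$ such that $\rho_{-1}|_{G_{\Q_7}}\cong\Sym^2r\otimes\eta$ over $\overline\Z_7$.
\end{lemma}
\begin{proof}
As $\overline\V$ is irreducible, the stable lattice in $\V_\lambda$ is unique up to scaling. The pairing of Lemma~\ref{lem:duality} can therefore be scaled to be perfect on it. Thus $\rho_{-1}\otimes\epsilon$ takes values in $\mathrm{O}_3(\OO)=\{\pm1\}\times\PGL_2(\OO)$. The resulting homomorphism $G_{\Q_7}\to\PGL_2(\OO)$ is de Rham. By results of Wintenberger, Conrad and Patrikis \cite[\S3.2]{Patrikis}, it has a de Rham lift $r$ to $\GL_2(\overline\Q_7)$. By compactness $r$ takes values in $\GL_2(\overline\Z_7)$.

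The two weights of $r$ differ by one, and after a cyclotomic twist they are $0,1$. The character $\eta$ defined by $\rho_{-1}\cong\Sym^2r\otimes\eta$ is then de Rham of weight zero, hence potentially unramified.
\end{proof}

\begin{lemma}\label{lem:ranktwo}
Let $r_1,r_2\colon G_{\Q_7}\to\GL_2(\overline\Z_7)$ be de Rham with Hodge--Tate weights $0,1$ and with irreducible reductions. For every sufficiently large finite extension $L/\Q_7$, both are crystalline on $G_L$, and $r_1|_{G_L}\sim r_2|_{G_L}$.
\end{lemma}
\begin{proof}
Take $L/\Q_7$ Galois and so large that both restrictions are semistable and residually trivial. Suppose that $r_i|_{G_L}$ is ordinary. Its inertia invariants then form a line, and this line is stable under $G_{\Q_7}$. This contradicts irreducibility. So neither restriction is ordinary.

A semistable non-crystalline representation with weights $0,1$ has slopes $0,1$ and is ordinary. Hence both restrictions are crystalline. After residually trivial unramified twists, both have determinant $\epsilon^{-1}$. Any two non-ordinary crystalline lifts of the trivial representation with these weights and this determinant lie on the same component, by \cite[Cor.~2.5.16]{KisinFlat} and \cite[Prop.~2.3]{Gee}.
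\end{proof}

\begin{lemma}\label{lem:neighbourhood}
There are a finite extension $L_0/\Q_7$ and a neighbourhood $\mathcal N$ of $-1$ in $U(\Q_7)$ with the following property. For every rational $t\in\mathcal N$, the representations $\rb_t$ and $\rb_{-1}$ are isomorphic on $G_{\Q_7}$, the restriction $\rho_t|_{G_{L_0}}$ is crystalline, and $\rho_t|_{G_{L_0}}\sim\rho_{-1}|_{G_{L_0}}$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:residual}(2) and the last two lemmas, $\rho_{-1}$ is potentially crystalline at $7$. The local system $\V_\lambda$ has a de Rham stalk, so it is de Rham on the analytification of $U_{\Q_7}$ \cite{LiuZhu}. By Shimizu's theorem \cite[Thm.~1.1]{Shimizu}, a de Rham local system which is potentially crystalline at a rational point becomes crystalline at all nearby classical points over a single finite extension. Call this extension $L_0$.

For each $k$, the reduction of our lattice modulo $\lambda^k$ is a finite \'etale cover of $U$. By Krasner's lemma we have $\rho_t\equiv\rho_{-1}\pmod{\lambda^k}$ on $G_{\Q_7}$, in suitable bases, as soon as $t$ is close enough to $-1$.

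Let $R$ be the crystalline lifting ring of $\rb_{-1}|_{G_{L_0}}$ with weights $0,1,2$. We enlarge the coefficients so that its components are geometrically irreducible. For $t$ near $-1$, the representation $\rho_t$ defines a point $x_t$ of $R$. The point $x_{-1}$ lies on a unique component. So there is $b\in R$ which vanishes on all other components and satisfies $x_{-1}(b)\ne0$. Choose $k$ with $x_{-1}(b)\not\equiv0\pmod{\lambda^k}$. Then $x_t(b)\neq0$ for all $t$ close enough to $-1$, and $x_t$ lies on the component of $x_{-1}$.
\end{proof}

\subsection{Proof of part (a)}\label{sec:proofa}

\begin{theorem}\label{thm:automorphy}
Let $a$ be $\lambda$-generic and suppose that $t=t_a\in\mathcal N$. Then $\rho_t$ is automorphic of weight zero over $\Q$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:residual}(1), the image of $\rb_t$ lies between $\Omega$ and $\F_7^\times\times\PGL_2(\F_7)$. By Tate's lifting theorem, $\rb_t$ is a twist of $\Sym^2\bar r$ for some $\bar r\colon G_\Q\to\GL_2(\overline\F_7)$. The projective image of $\bar r$ contains $\PSL_2(\F_7)$, and $\bar r$ is odd by Proposition~\ref{prop:fibre}(1). Hence $\bar r$ is modular \cite{KW}, and a twist of it comes from a newform $g$ of weight two, of level possibly divisible by $7$ \cite{AshStevens}.

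Let $r_g$ be the $7$-adic representation of $g$, normalised to have weights $0,1$. The form $g$ has no complex multiplication, so its symmetric square is cuspidal \cite{GJ}. Twisting by the Teichm\"uller lift $\omega$ of a suitable character, we obtain a regular algebraic cuspidal representation $\pi$ of $\GL_3(\A_\Q)$ of weight zero with
\[
r_\iota(\pi)=\Sym^2r_g\otimes\omega,\qquad\overline{r_\iota(\pi)}\cong\rb_t .
\]

Let $r$ and $\eta$ be as in Lemma~\ref{lem:symsquare}. Since $\rb_t\cong\rb_{-1}$ on $G_{\Q_7}$, Proposition~\ref{prop:residual}(2) shows that both $r$ and $r_g|_{G_{\Q_7}}$ have irreducible reduction. Choose a Galois extension $L/\Q_7$ containing $L_0$ which is large enough for Lemma~\ref{lem:ranktwo}, and over which $\eta$ and $\omega$ are unramified and residually trivial. On $G_L$ we then have
\[
r_\iota(\pi)\sim\Sym^2r_g\sim\Sym^2r\sim\rho_{-1}\sim\rho_t .
\]
Moreover, the base change of $\pi_7$ to $L$ is unramified, because $r_g|_{G_L}$ is crystalline \cite{Saito}.

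By \cite[Lem.~4.1.2]{CHT} there is an imaginary CM field $F$, soluble and Galois over $\Q$ and linearly disjoint from $\Q(\rb_t,\zeta_7)$, whose completions above $7$ contain $L$. The base change $\pi_F$ and $\rho_t|_{G_F}$ satisfy the local conditions of Theorem~\ref{thm:bcgnt}.

We check the global conditions. The projective image of $G_F$ has abelianisation of order at most two, while $[F(\zeta_7):F]=6$. So Lemma~\ref{lem:scalar} applies. As $\Omega$ is perfect, the group $H=\rb_t(G_{F(\zeta_7)})$ contains $\Omega$, with index prime to $7$. Thus $H$ is absolutely irreducible and satisfies (E1). As an $\Omega$-module,
\[
\ad\rb_t=\Sym^0\oplus\Sym^2\oplus\Sym^4
\]
is a sum of three distinct absolutely simple modules. The image of $\operatorname{diag}(2,4)\in\SL_2(\F_7)$ in $\Omega$ has the distinct eigenvalues $4,1,2$, and it fixes the vector of weight zero in each summand. This gives (E2).

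By Proposition~\ref{prop:variant}, $\rho_t|_{G_F}$ is automorphic of weight zero. By soluble descent, so is $\rho_t$.
\end{proof}

Let $\Sigma$ be a finite set of odd primes $q\equiv2,4\pmod7$. These primes split in $K$. Choose $k$ so large that $t_a\in\mathcal N$ whenever $7^k\mid a$, and let $a$ run through the integers provided by Proposition~\ref{prop:parameters}. Theorem~\ref{thm:automorphy} attaches to each $a$ a cuspidal representation $\pi_a$ of weight zero.

Comparing Frobenius polynomials shows that every Galois representation attached to $\pi_a$ is a member of the compatible system $(\rho_{t_a,\lambda'})$. So $\pi_a$ has full monodromy. Its Hecke eigenvalues lie in $K$ by Remark~\ref{rem:coefficients}, and no two of the $\pi_a$ are twists by Lemma~\ref{lem:ramification}.

At $q\in\Sigma$, a generator of tame inertia has eigenvalues $\zeta,\zeta^2,\zeta^4$. Frobenius conjugates this generator to its $q$-th power, so it permutes the three eigenlines cyclically. The local Galois representation is therefore irreducible. By Varma's theorem \cite{Varma}, it agrees up to semisimplification with the Langlands parameter of $\pi_{a,q}|\det|^{-1}$. Hence $\pi_{a,q}$ is supercuspidal. This proves part (a). \qed

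\subsection{Proof of part (b)}
We turn to case (I), in which $E=K=\Q(\sqrt{-3})$.

\begin{proposition}\label{prop:ordinary}
Let $a$ be admissible, let $p>3$ be a prime dividing $a^2+3$, and let $\lambda\mid p$. Then $\rho_{t_a,\lambda}|_{G_{\Q_p}}$ is upper triangular, with diagonal characters which agree with $1,\epsilon^{-1},\dots,\epsilon^{1-n}$ on an open subgroup of inertia.
\end{proposition}
\begin{proof}
We have $p\equiv1\pmod3$, so $E_\lambda=\Q_p$. First take a place $\lambda'\nmid p$. By Lemma~\ref{lem:ramification}, a generator $\tau$ of tame inertia at $p$ acts on $\rho_{t_a,\lambda'}$ with a unipotent Jordan block of size $n-1$ and the simple eigenvalue $\zeta$. The Weil--Deligne representation is thus the sum of an unramified twist of the special representation of dimension $n-1$ and a ramified character. A geometric Frobenius element $\Phi$ has eigenvalues
\[
\gamma,\ p\gamma,\ \dots,\ p^{n-2}\gamma\qquad\text{and}\qquad\gamma'
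\]
on the two summands. The trace of $\Phi\tau^i$ is $(1+p+\dots+p^{n-2})\gamma+\zeta^i\gamma'$. By Proposition~\ref{prop:fibre}(2) it lies in $E$ for all $i$, so $\gamma,\gamma'\in E$. By the same proposition, $\Phi$ has the same eigenvalues on $\WD(\rho_{t_a,\lambda}|_{G_{\Q_p}})$.

Let $v$ be the valuation of $E_\lambda=\Q_p$. The slopes of $D_{\mathrm{pst}}(\rho_{t_a,\lambda})$ are therefore the \emph{integers}
\[
v(\gamma),\ v(\gamma)+1,\ \dots,\ v(\gamma)+n-2\qquad\text{and}\qquad v(\gamma').
\]
By weak admissibility they lie in $[0,n-1]$ and add up to $0+1+\dots+(n-1)$. Hence $(v(\gamma),v(\gamma'))$ is $(0,n-1)$ or $(1,0)$. In either case the slopes are $0,1,\dots,n-1$.

For each $i$, the part of slope at most $i$ is stable under Frobenius, monodromy and the Galois action. Its Newton number is $0+\dots+i$, and its Hodge number is at least that. So it is weakly admissible. These subobjects give a stable flag whose graded pieces are de Rham characters of weights $0,1,\dots,n-1$, in this order.
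\end{proof}

By Proposition~\ref{prop:monodromy} we can choose a prime $p>2(n+1)$ with $p\equiv1\pmod3$, and a place $\lambda\mid p$, such that $\Lambda$ modulo $\lambda$ contains $\SL_n(\F_p)$. Let $a$ be one of the infinitely many integers given by Proposition~\ref{prop:parameters} for $\Sigma=\{p\}$, and put $\rho=\rho_{t_a,\lambda}$. By Proposition~\ref{prop:fibre}, Lemma~\ref{lem:ramification} and Proposition~\ref{prop:parameters}, only the automorphy remains to be proved.

Since $\SL_n(\F_p)$ is perfect, the group $H=\rb(G_{K(\zeta_p)})$ lies between $\SL_n(\F_p)$ and $\GL_n(\F_p)$. So (E1) holds. The simple submodules of $\ad\rb$ are the scalars and $\ad^0\rb$, and a diagonal element of $\SL_n(\F_p)$ with distinct entries verifies (E2) for both. Condition (E3) holds for every absolutely irreducible group when $p>2(n+1)$, by the appendix to \cite{Thorne}. The projective image of $G_K$ has abelianisation of order at most $n<p-1$, so Lemma~\ref{lem:scalar} applies.

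By Proposition~\ref{prop:ordinary} and Theorem~\ref{thm:qian}, there is a CM field $F'\supset K$ over which $\rho$ is automorphic of weight zero. Let $F$ be the maximal totally real subfield of $F'$. The representation $\rho$ is defined on $G_F$, and it is irreducible on $G_{F'}$ by Zariski density. Quadratic descent gives a regular algebraic cuspidal representation $\pi$ of $\GL_n(\A_F)$ of weight zero with $r_\iota(\pi)\cong\rho|_{G_F}$. The other Galois representations of $\pi$ are the restrictions of the $\rho_{t_a,\lambda'}$. As $\GL_n$ is connected, they all have dense image. This proves part (b). \qed

\subsection{Counting by conductor}\label{sec:count}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
We bound the conductors of the representations $\pi_a$ of Section~\ref{sec:proofa}, with $\Sigma$ empty. Let $q$ be a prime and take $\lambda'\nmid q$. By \cite{Varma}, the conductor exponent of $\pi_{a,q}$ is at most three plus the Swan conductor of $\rho_{t_a,\lambda'}$ at $q$.

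Suppose that $q\nmid14(a^2+7)$. Then the semisimplified parameter of $\pi_{a,q}$ is unramified and pure. No two of its Frobenius eigenvalues have ratio $q$, so the monodromy operator vanishes and $\pi_{a,q}$ is unramified. If $q\ne7$ divides $a^2+7$, the ramification is tame and the exponent is at most three.

Finally let $q\in\{2,7\}$. The Swan conductor depends only on the reduction of $\rho_{t_a,\lambda'}|_{G_{\Q_q}}$ modulo $\lambda'$. By Krasner's lemma, this reduction is that of the fibre at $-1$ if $14^k\mid a$ and $k$ has been chosen large enough. The exponents at $2$ and $7$ are then bounded.

The conductor of $\pi_a$ is therefore at most $C(a^2+7)^3$ for a constant $C$. The integers $a$ run through a set of positive density, and they give distinct twist classes. The corollary follows.
\end{proof}

\end{document}
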